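# Suslin's conjecture on the image of the Suslin–Hurewicz map holds in all degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every infinite field $F$ and every $n\ge 1$, the image of the Suslin–Hurewicz map $K_n(F)\to K_n^M(F)$ is $(n-1)!\,K_n^M(F)$, as Suslin conjectured in 1984. The same holds for regular local rings containing an infinite field, and for all local $\mathbb Q$-algebras.

## 1. Introduction

Let $A$ be a commutative local ring with infinite residue field. By Suslin [Su] and Nesterenko–Suslin [NS], the map $H_i(GL_mA)\to H_i(GL\,A)$ is bijective for $i\le m$, and products of classes in $H_1(GL_1A)$ give an isomorphism $K_n^M(A)\cong H_n(GL_nA)/H_n(GL_{n-1}A)$. The *Suslin–Hurewicz map* is the composite
$$\sigma_n\colon K_n(A)\to H_n(GL\,A)\cong H_n(GL_nA)\to K_n^M(A).$$
Its composite with the product map $K_n^M(A)\to K_n(A)$ is multiplication by $\pm(n-1)!$. So its image contains $(n-1)!\,K_n^M(A)$. Suslin [Su, p. 370] conjectured equality for infinite fields.

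**Previous results.** The conjecture is trivial for $n\le2$.

- For $n=3$, Suslin showed that it is equivalent to the degree three Milnor conjecture on quadratic forms, proved by Merkurjev–Suslin [MS] and Rost.
- Asok, Fasel and Williams [AFW] treated $n=5$, for essentially smooth local algebras over infinite fields of characteristic $\ne2,3$. They also proposed extending the conjecture to local rings.
- Röndigs [Rö] treated $n=4$ under the same hypotheses.

These are the only degrees recorded as known in August 2026 [X, Remark 3.3.14]. We prove the conjecture in all degrees and all characteristics.

**Theorem A.** *Let $A$ be a local ring containing an infinite field $k$, and let $n\ge1$.*

1. *If $A$ is regular (for example a field), or if $\operatorname{char}k=0$, then $\sigma_n(K_n(A))=(n-1)!\,K_n^M(A)$.*
2. *If $\operatorname{char}k=p>0$ and $A$ is arbitrary, then $\sigma_n(K_n(A))\subset N K_n^M(A)$, where $N$ is the prime-to-$p$ part of $(n-1)!$. In particular the equality in (1) holds for $n\le p$.*

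We make no claim in mixed characteristic, or about the $p$-part for singular rings of characteristic $p$.

By [AFW, Theorem 2.18], the sheaf $\mathbf S_n$ of Asok–Fasel is the cokernel of $\sigma_n$. Inserting Theorem A into [AF1, Theorem 1] gives the following description, conjectured in [AF2].

**Corollary B.** *Over an infinite perfect field of characteristic $\neq2$, we have $\mathbf S_n\cong\mathbf K_n^M/(n-1)!$ for all $n\ge2$. The kernel of the epimorphism $\pi_n^{\mathbb A^1}(BSL_n)\to\mathbf K_n^Q$ is $\mathbf K^M_{n+1}/n!$ for odd $n\ge3$, and is $\mathbf K^M_{n+1}/n!\times_{\mathbf K^M_{n+1}/2}\mathbf I^{n+1}$ for even $n\geq 2$.*

**Remark.** We do not use the earlier cases. The last step in the proof of [Rö, Theorem 4.8] identifies the kernel of $K^{MW}_*\to K^M_*/12$, $x\mapsto2x$, with the ideal $(\eta,6)$. That kernel also contains $[-1]$. As written, that argument therefore appears to bound the image only by $6K_4^M+\{-1\}K_3^M$. Theorem A confirms the result stated there.

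**Method.** Up to sign, $\sigma_n$ is the Chern class $c_n$. On the relevant stage of the slice filtration, $c_n$ is a stable operation, and for $n\ge5$ it is twice a stable operation (§7). The main work is an integrality theorem for stable operations, valid up to elements of order two (Theorem C). We prove it by a Galois-twisted Bott periodicity, with two extra arguments at the prime $2$.

The use of cyclotomic extensions in §5 is inspired by the secondary transfer of Dwyer–Friedlander [DF] and by Kahn's anti-Chern classes [Ka]. The operations in §4 are analogues of Adams's integral Chern character classes [Ad]. The passage to singular rings is Hoobler's henselian pair trick.

## 2. Conventions and the stable theorem

We work in the motivic stable homotopy category $SH(\mathbb Q)$, with unit $\mathbf 1$ and integral motivic cohomology spectrum $H$. Until §8, $F$ is an arbitrary field of characteristic zero. Put
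$$\pi_s(E)=\bigoplus_m\pi_s(E)_m,\qquad \pi_s(E)_m=[S^{s,0},\Sigma^{m,m}E_F]_{SH(F)}.$$
We call $E$ *$s$-connective* if $\pi_i(E)=0$ for all $i<s$ and all $F$. For a number field $L$, we write $L_+$ for $\Sigma^\infty\operatorname{Spec}(L)_+$. It is self-dual. We use the following standard results.

**(F1)** (Morel [Mo].) The spectrum $S^{a,b}\wedge X_+$ is $(a-b)$-connective for smooth $X$, and connectivities add under smash products. Each $\pi_s(E)$ is naturally a module over $\pi_0(\mathbf 1)=K_*^{MW}(F)$. We have $K_*^{MW}/\eta=K_*^M$ and $K_*^{MW}[\eta^{-1}]=W[\eta^{\pm1}]$, and $h\eta=0$ for $h=2+\eta[-1]$.

**(F2)** (Rost–Voevodsky [V2].) The spectrum $H$ is $0$-connective and $\pi_0(H)=K_*^M(F)$. The map $H^p(F,\mathbb Z(m))\to H^p_{et}(F,\mathbb Z(m))$ is bijective for $p\le m+1$. In particular $H^{m+1}_{et}(F,\mathbb Z(m))=0$, and
$$\pi_s(H/M)_m=H^{m-s}_{et}(F,\mu_M^{\otimes m})\qquad(s\ge0).$$

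**(F3)** ([Le], [Sp, §5], [Ho].) The effective cover $kgl$ of the $K$-theory spectrum $KGL$ is a very effective commutative ring spectrum. There is a cofibre sequence of $kgl$-modules
$$\Sigma^{2,1}kgl\xrightarrow{v}kgl\xrightarrow{u}H\xrightarrow{\partial}\Sigma^{3,1}kgl,$$
where $u$ is a ring map. Moreover $kgl\simeq MGL/(a_2,a_3,\dots)$. Here the $a_i$ are polynomial generators of the Lazard ring, chosen so that the multiplicative formal group law sends $a_1$ to $v$ and the other $a_i$ to $0$.

**(F4)** (Bass–Tate [BT].) For a number field $L$ and $e\ge3$, the group $K_e^M(L)$ is killed by $2$. The group $K_e^M(\mathbb Q)$ is generated by $\{-1\}^e$.

Fix a prime $\ell$. An *operation of weight $r$* is a class $\theta\in H^{2r,r}(kgl;\mathbb Z_{(\ell)})$. Its *degree* is $\theta_*(v^r)\in\mathbb Z_{(\ell)}$. For $r\ge1$, the composite $\theta v$ is an operation of weight $r-1$ with the same degree. If $M$ is a power of $\ell$, then $\theta$ induces a map
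$$\theta\colon\pi_r(kgl/M)\to\pi_0(H/M)=K_*^M(F)/M.$$

Let $\mathfrak t\subset K_*^M(F)$ be the ideal of elements killed by $2$. It contains $\{-1\}$. We say that an element of $K_*^M(F)/M$ lies in an ideal of $K_*^M(F)$ if it lies in the image of that ideal.

**Theorem C.** *Let $M=\ell^\nu$ with $\nu\ge4$, and let $\theta$ have weight $r$ and degree $d$. Then $\theta$ maps $\pi_r(kgl/M)$ into $dK_*^M(F)+\mathfrak t$. If $r\le1$, it maps it into $dK_*^M(F)$.*

The proof occupies §§3–6.

## 3. Two lemmas on cells

A *cell* is a spectrum $S^{2i+e,i}\wedge L_+$, with $i,e\in\mathbb Z$ and $L$ a number field. Its *excess* is $e$ and its *height* is $i+e$. A *finite complex* is a finite iterated extension of cells. A spectrum $Z$ *has excess $\ge e$* if every map from a compact spectrum to $Z$ factors through a finite complex whose cells have excess $\ge e$.

This property is preserved by filtered colimits, by suspension, and by $\Sigma^{2i,i}$ for all $i\in \mathbb Z$. It is also preserved by extensions $Z'\to Z\to Z''$. Indeed, given $K\to Z$ with $K$ compact, factor $K\to Z''$ through a suitable finite complex $Y''$. Then factor $G=\operatorname{fib}(K\to Y'')\to Z'$ through a suitable $Y'$. The map $K\to Z$ factors through $K\sqcup_GY'$, which is an extension of $Y''$ by $Y'$.

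The Schubert stratification of Grassmannians shows that $MGL$ has excess $\ge0$. By (F3), so does $kgl$. Cells are dualizable, and excess adds under smash products of cells. Hence $kgl\wedge P$ has excess $\ge e$ whenever $P$ is a finite complex with cells of excess $\ge e$.

**Lemma 3.1.** *Let $Z$ have excess $\ge3$, and let $f\colon Z\to\Sigma^{2r,r}H/M$ be a map in $SH(\mathbb Q)$. Then $f$ maps $\pi_r(Z)$ into $\mathfrak t$.*

*Proof.* Applying $\Sigma^{-2r,-r}$, we may assume $r=0$. Since $F$ is a filtered colimit of smooth $\mathbb Q$-algebras, a given element of $\pi_0(Z)_m$ comes from a map with compact source. So we may assume that $Z$ is a finite complex with cells of excess $\ge3$.

If $C,C'$ are cells with $\operatorname{height}C\le\operatorname{height}C'$, then $[C,\Sigma C']=0$ by (F1). We can therefore reorder the cells to obtain a filtration $Z_{\le a}$ such that $Z_{\le a}/Z_{\le a-1}$ is the direct sum of the cells of height $a$. The quotient $Z/Z_{\le0}$ is $1$-connective, so we may assume $Z=Z_{\le0}$.

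Since $H/M$ is $0$-connective, $f$ vanishes on $Z_{\le-1}$. Thus $f$ factors through a finite sum of cells $S^{-e,-e}\wedge L_+$ with $e\ge3$. A map from such a cell to $H/M$ is an element of $K_e^M(L)/M$. By (F4), it lifts to a map to $H$ that is killed by $2$. Hence $f$ is the reduction of a map $Z\to H$ that is killed by $2$. ∎

**Lemma 3.2.** *Let $W$ be a finite complex with cells $S^{a,0}\wedge L_+$, where $a\le a_0$. Let $C(W)$ be its étale motive, a bounded complex of permutation Galois modules. For $m\ge0$ and $s\ge a_0-1$, change of topology gives an isomorphism*
$$\pi_s(H\wedge W)_m\cong H^{m-s}_{et}(F,C(W)\otimes\mathbb Z(m)).$$

*Proof.* For a single cell, the map is
$$H^{m-s+a}(F\otimes L,\mathbb Z(m))\to H_{et}^{m-s+a}(F\otimes L,\mathbb Z(m)).$$
By (F2), it is bijective for $s\ge a_0-1$ and injective for $s=a_0-2$. This pair of properties is preserved by extensions. ∎

## 4. Operations of small weight

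In §§4–6, all spectra and cohomology groups are localized at $\ell$. This preserves bounds on excess.

**Lemma 4.1.** *Suppose that $r\le1$, or that $\ell=2$ and $r\le3$. Then the operations of weight $r$ form a free $\mathbb Z_{(\ell)}$-module on one generator $\theta_r$, of degree $2^r$. For $\ell=2$ we have*
$$\theta_1\equiv Sq^2u\pmod 2,\qquad u\partial=\beta Sq^2,$$
*where $\beta$ is the integral Bockstein.*

*Proof.* The module $H\wedge MGL$ is a sum of copies of $\Sigma^{2i,i}H$, indexed by the monomials in $R=\mathbb Z_{(\ell)}[b_1,b_2,\dots]$. The Hurewicz map classifies the formal group law with exponential $x+\sum b_ix^{i+1}$. The Hurewicz images $\bar a_i$ of the $a_i$ satisfy $\bar a_1=\pm2b_1$. Modulo decomposables, they satisfy $\bar a_2\equiv\pm3b_2$ and $\bar a_3\equiv\pm2b_3$.

Killing $a_i$ does not change cohomology in weights $<i$. For $\ell=2$, multiplication by $\bar a_2$ on $R$ is split injective. So $H\wedge MGL/a_2$ is a sum of copies of $\Sigma^{2i,i}H$, indexed by a basis of $R/\bar a_2$. Also $H^{2r-7,r-3}(MGL/a_2)=0$ for $r\le3$. In the stated range, the operations of weight $r$ are therefore the linear forms on the degree $r$ part of $R/(\bar a_2,\bar a_3)$.

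These forms make up a free module of rank one. The substitution $b_i\mapsto2^i/(i+1)!$ is $\ell$-integral in this range. It kills $\bar a_2$ and $\bar a_3$, because $(e^{2x}-1)/2$ is the exponential of the multiplicative law $x+y+2xy$. It sends $b_1^r$ to $1$, so it is a generator. It sends $\bar a_1^r$ to $\pm2^r$. Adjusting the sign gives $\theta_r$.

Let $\ell=2$. Both $\theta_1$ and $Sq^2u$ are nonzero in $H^{2,1}(kgl;\mathbb Z/2)=H^{2,1}(MGL;\mathbb Z/2)=\mathbb Z/2$, so they agree there. The relation $\theta_1v=2u$ extends to a map from the cofibre sequence (F3) to
$$\Sigma^{2,1}H\xrightarrow{2}\Sigma^{2,1}H\to\Sigma^{2,1}H/2.$$
This gives $\vartheta\colon H\to\Sigma^{2,1}H/2$ with $\vartheta u=Sq^2u$ and $\beta\vartheta=u\partial$. Since $H^{-1,0}(kgl;\mathbb Z/2)=0$, we get $\vartheta=Sq^2$. ∎

Recall that $H^{*,*}(F;\mathbb Z/2)=(K_*^M(F)/2)[\tau]$, with $\tau$ in bidegree $(0,1)$. Put $\rho=\{-1\}$. By [V1], we have $Sq^1\tau=\rho$, $Sq^2\tau=0$, and
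$$Sq^2(xy)=Sq^2x\cdot y+x\cdot Sq^2y+\tau\, Sq^1x\cdot Sq^1y.$$

Let $4\mid M$, and let $Y$ be a smash product of copies of $\mathbf 1/M$ and of its dual $(\mathbf 1/M)^\vee=\Sigma^{-1}\mathbf 1/M$. The mod $2$ cohomology of $Y_F$ is free over $H^{*,*}(F;\mathbb Z/2)$ on classes of weight zero, and these classes are killed by $Sq^1$ and $Sq^2$. For $\mathbf 1/M$, this follows by pulling back along $\mathbf 1/M\to\mathbf 1/2$, which has even degree on the top cell. The Cartan formula gives the general case. So for a class $e$ of weight zero and $\alpha\in K_*^M(F)/2$,
$$Sq^2(\alpha e)=Sq^2(\tau\alpha e)=0,\qquad Sq^2(\tau^2e)=\tau\rho^2e.\tag{4.1}$$

**Proposition 4.2.** *Theorem C holds for $r\le1$. For $\ell=2$ and $r\le1$, it also holds with $M=8$.*

*Proof.* By Lemma 4.1, the only nontrivial case is $\ell=2$ and $\theta=\theta_1$. View $x\in\pi_1(kgl/M)_m$ as a class in $kgl^{m-1,m}(Y_F)$, where $Y=(\mathbf 1/M)^\vee$. Modulo $2$, the class $u(x)$ has the form $\tau\alpha e+\alpha'e'$, with $e,e'$ of weight zero. By (4.1), $Sq^2u(x)=0$. Hence $\theta_1(x)$ is divisible by $2$ in $H^{m+1,m+1}(Y_F)=K^M_{m+1}(F)/M$. ∎

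## 5. Twisted Bott periodicity

Let $M=\ell^\nu$ with $\nu\ge4$. Put $j=2$ if $\ell$ is odd, and $j=4$ if $\ell=2$.

**Lemma 5.1.** *There are a finite cyclic extension $L/\mathbb Q$ with group $\Gamma=\langle\gamma\rangle$, an integer $c>1$, and a class $b\in K_{2j}(L;\mathbb Z/M)$ such that:*

1. *$\gamma b=cb$;*
2. *$b$ maps to a generator of $K_{2j}(\overline{\mathbb Q};\mathbb Z/M)\cong\mu_M^{\otimes j}$;*
3. *$c^{|\Gamma|}-1$ has $\ell$-adic valuation $\nu$.*

*Proof.* For odd $\ell$, choose an integer $g>1$ that topologically generates $\mathbb Z_\ell^\times$. Take $L=\mathbb Q(\mu_M)$, let $\gamma$ raise roots of unity to the power $g$, and put $c=g^2$. Let $b$ be the square of the Bott element attached to a generator of $\mu_M$. Properties (1) and (3) are immediate. Property (2) is Suslin's computation [W, §VI.1].

For $\ell=2$, let $L$ be the maximal real subfield of $\mathbb Q(\mu_{M/4})$. Let $\gamma$ be induced by the fifth power map on roots of unity, and put $c=5^4$. Then $|\Gamma|=M/16$, which gives (3).

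Put $\mathcal O=\mathcal O_L[1/2]$. We use two facts from the computation of Rognes–Weibel ([RW]; see also [W, §VI.9]).

- The finite group $K_8(\mathcal O)$ has $2$-rank $s+t-1$, where $s$ is the number of primes above $2$ and $t$ is the $2$-rank of $\operatorname{Pic}\mathcal O$.
- The $2$-primary torsion of $K_7(\mathcal O)$ maps isomorphically onto $H^0(L,\mathbb Q_2/\mathbb Z_2(4))\subset K_7(\overline{\mathbb Q})$.

Here $s=1$, and $t=0$ by Weber's theorem that $L$ has odd class number. Also $H^0(L,\mathbb Q_2/\mathbb Z_2(4))=\mu_M^{\otimes4}$. So $K_8(\mathcal O;\mathbb Z/M)\to K_8(\overline{\mathbb Q};\mathbb Z/M)$ is a Galois-equivariant isomorphism. Let $b$ be the image in $K_8(L;\mathbb Z/M)$ of a generator. ∎

**Proposition 5.2.** *If Theorem C holds in weight $j-1$, then it holds in every weight $r\ge j$.*

*Proof.* Motivic cohomology with finite coefficients vanishes in negative degrees. So (F3) gives
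$$K_{2j}(L;\mathbb Z/M)\cong[S^{2j,0}\wedge L_+,\Sigma^{2j,j}kgl/M]=[S^{0,-j}\wedge L_+,kgl/M].$$
Let $W$ be the cofibre of $\gamma-c$ on $L_+$, and put $P=\Sigma^{0,-j}W$. Then $P$ is $j$-connective, and its cells have excess $\ge2j\ge4$. By Lemma 5.1(1), $b$ extends to $P$. Extending linearly, and then changing rings along $u$, we obtain maps
$$B\colon kgl\wedge P\to kgl/M,\qquad T\colon H\wedge P\to H/M.$$

We claim that $T$ is bijective on $\pi_s$ for $s\ge j$. The complex $C(W)$ is $\gamma-c\colon\mathbb Z_{(\ell)}[\Gamma]\to\mathbb Z_{(\ell)}[\Gamma]$. By Lemma 5.1(3), this map is injective with cyclic cokernel of order $M$. By Lemma 5.1(2), the class $u(b)\in H^0(L,\mu_M^{\otimes j})$ is a generator. So the map $C(W)\to\mu_M^{\otimes j}$ induced by $T$ is a quasi-isomorphism. The claim now follows from Lemma 3.2, with $a_0=1$, and (F2).

Let $E$ be the cofibre of $B$. Then $E/v$ is the cofibre of $T$. The claim and the $j$-connectivity of $H\wedge P$ give $\pi_s(E/v)=0$ for $s\ge j$. Hence
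$$v^{r-j+1}\colon\pi_{j-1}(E)\to\pi_r(E)$$
is surjective. Also $\pi_{j-1}(kgl/M)\to\pi_{j-1}(E)$ is bijective, because $kgl\wedge P$ is $j$-connective. So every $x\in\pi_r(kgl/M)$ can be written as
$$x=B(z)+v^{r-j+1}x',\qquad z\in\pi_r(kgl\wedge P),\quad x'\in\pi_{j-1}(kgl/M).$$
By Lemma 3.1, $\theta B(z)$ lies in $\mathfrak t$. The operation $\theta v^{r-j+1}$ has weight $j-1$ and degree $d$, so the hypothesis applies to the second term. ∎

Propositions 4.2 and 5.2 prove Theorem C for odd $\ell$. For $\ell=2$, it remains to treat weights two and three.

## 6. Weights two and three at the prime 2

Let $\ell=2$. The Galois module $\mu_8^{\otimes2}$ is trivial over $\mathbb Q$. Fix a generator $\zeta\in H^{0,2}(\mathbb Q;\mathbb Z/8)$. By (F2), multiplication by $\zeta$ gives isomorphisms $\pi_s(H/8)\to\pi_{s+2}(H/8)$ for $s\ge0$.

**Proposition 6.1.** *An operation $\theta$ of weight $2$ and degree $d$ maps $\pi_2(kgl/8)$ into $dK_*^M(F)+\mathfrak t$.*

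*Proof.* Form the cofibre sequence
$$\Sigma^{2,1}kgl\xrightarrow{\theta v}\Sigma^{4,2}H\xrightarrow{\iota}Q\xrightarrow{p}\Sigma^{3,1}kgl.$$
Since $\iota\theta v=0$, there is a map $\delta\colon H\to Q$ with $\delta u=\iota\theta$. We have an exact sequence of $K_*^{MW}(F)$-modules
$$\pi_1(kgl/8)\xrightarrow{\theta v}K_*^M(F)/8\xrightarrow{\iota}\pi_2(Q/8)\xrightarrow{p}K_*^M(F)/8\to0.$$
By Proposition 4.2, the kernel of $\iota$ lies in $dK_*^M(F)$. So it suffices to show that $\delta u(x)\in\iota(\mathfrak t)$ for each homogeneous $x\in\pi_2(kgl/8)$.

First work over $\mathbb Q$. Choose an integral class $g\in\pi_2(Q)$ with $p(g)=1$, and write $g$ also for its image in $\pi_2(Q/8)$. This image satisfies $8g=0$. It also satisfies $\eta g=\iota(e)$ for some $e\in\mathbb Z/8$, because $p(\eta g)=0$. The element $p\delta(\zeta)$ lies in $K_3^M(\mathbb Q)/8$. So (F4) gives
$$\delta(\zeta)=\epsilon[-1]^3g+\iota(w),\qquad\epsilon\in\{0,1\},\quad w\in K_4^M(\mathbb Q),\quad 2w=0.$$

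Now work over $F$. Write $u(x)=a\zeta$ with $a\in K_*^{MW}(F)$. Then
$$\delta u(x)=\epsilon\, a[-1]^3g+\iota(aw),$$
and $aw\in\mathfrak t$. We may therefore assume $\epsilon=1$.

Since $p\delta u=p\iota\theta=0$, the element $a[-1]^3$ vanishes in $K_*^M(F)/8$. Thus there are homogeneous $z,z'\in K_*^{MW}(F)$ with
$$a[-1]^3=8z+\eta z'.$$
Over $F(\sqrt{-1})$ we have $\eta[-1]=0$ and $2\eta=0$. Multiplying the equation by $\eta$ shows that $\eta^2z'=0$ there. So $z'$ has zero image in the Witt ring of $F(\sqrt{-1})$. By the Milnor conjecture $K^M_*/2\cong I^*/I^{*+1}$ [OVV], it has zero image in $K_*^M(F(\sqrt{-1}))/2$.

The kernel of $K_*^M(F)/2\to K_*^M(F(\sqrt{-1}))/2$ is the ideal $(\rho)$, by (F2) and the Galois cohomology sequence of a quadratic extension. Hence we can write $z'=[-1]z_1+hz_2+\eta z_3$. Using $8g=0$, $h\eta=0$ and $\eta\,\iota(e)=0$, we obtain
$$a[-1]^3g=z'\eta g=[-1]z_1\,\iota(e)\in\iota(\mathfrak t).\qquad∎$$

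**Proposition 6.2.** *If $x\in\pi_3(kgl/8)$ lifts to $\pi_3(kgl/16)$, then $\theta_3(x)\in K_*^M(F)/8$ lies in $\mathfrak t$.*

*Proof.* Put $L=\mathbb Q(\sqrt{-1})$. Define $U$ and $V$ by the cofibre sequences
$$L_+\to\mathbf 1\xrightarrow{\omega}U,\qquad V\to\mathbf 1\xrightarrow{\omega\wedge\omega}U\wedge U.$$
Then $V$ is an extension of $L_+\wedge U\simeq\Sigma L_+$ by $L_+$. So $P=\Sigma^{0,-2}V/8$ is a $2$-connective finite complex with cells of excess $\ge4$. Extend $\zeta$ to a map $t\colon S^{0,-2}/8\to H/8$, and let $t_P\colon P\to H/8$ be its pullback.

*Step 1: $t_P$ lifts to $kgl/8$.*

By duality, regard $t$ as a class in $H^{0,2}(Y)$, where $Y=\mathbf 1/8\wedge(\mathbf 1/8)^\vee$. Put $Z=V\wedge Y$. The obstruction to lifting is $\partial(t|_Z)\in kgl^{3,3}(Z)$.

The cells of $V/8$ are $\Sigma^aL_+$ with $a\le2$, and $L$ has $2$-cohomological dimension $2$. Hence
$$H^{2i+1,i+2}(Z)=H^{2i+1,i+2}(V/8;\mathbb Z/8)=0\qquad(i\ge2).$$
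For large $i$, we have $kgl^{2i+1,i+2}(Z)=0$ by connectivity. Descending induction gives $kgl^{5,4}(Z)=0$. So $u$ is injective on $kgl^{3,3}(Z)$. By Lemma 4.1, it remains to show that $Sq^2(t)|_Z=0$.

Modulo $2$, we have $t=\tau^2e+\tau\alpha e'$, with $e,e'$ of weight zero and $\alpha\in K_1^M(\mathbb Q)/2$. By (4.1), $Sq^2t=\tau\rho^2e$. The mod $2$ class $\rho$ vanishes over $L$, so it factors through $\omega$. Thus $\rho^2$ factors through $\omega\wedge\omega$, and so vanishes on $V$. This proves Step 1.

Choose a lift. As in §5, it gives compatible maps $B\colon kgl\wedge P\to kgl/8$ and $T\colon H\wedge P\to H/8$. Up to the shift $\Sigma^{0,-2}$, the map $T$ is $V\wedge H/8\to H/8$ followed by multiplication by $\zeta$.

*Step 2: $y=u(x)$ lies in the image of $T$.*

We may assume $y\in H^{m-3}_{et}(F,\mu_8^{\otimes m})$ with $m\ge3$. Write $y=\zeta y'$ with $y'\in\pi_1(H/8)_{m-2}$. We must show that $y'$ maps to zero in $\pi_1(U\wedge U\wedge H/8)$.

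The complex $C(U)$ is quasi-isomorphic to the sign representation of $\operatorname{Gal}(L/\mathbb Q)$, placed in homological degree one. So $C(U\wedge U)\simeq\mathbb Z[2]$. Lemma 3.2, with $a_0=2$, gives
$$\pi_1(U\wedge U\wedge H)_{m-2}=H^{m-1}_{et}(F,\mathbb Z(m-2))=0.$$
Hence the integral Bockstein $\beta_8$ is injective on $\pi_1(U\wedge U\wedge H/8)_{m-2}$. It therefore suffices to show that $\beta_8y'\in K^M_{m-2}(F)$ is killed by $\omega$. Equivalently, we must show that it is a norm from $F\otimes L$.

Modulo $2$, the class $\beta_8y'$ is the obstruction to lifting $y'$ to coefficients $\mu_{16}^{\otimes(m-2)}$. The cyclotomic character satisfies $\chi^2\equiv1+8\varepsilon\pmod{16}$, where $\varepsilon$ is the quadratic character of $\mathbb Q(\sqrt2)$. On inhomogeneous cochains, twisting $\mu_{16}^{\otimes(m-2)}$ by $\chi^2$ changes the differential by $8\varepsilon\cup-$. So the obstructions to lifting $y$ and $y'$ differ by $\varepsilon\cup\bar y$, where $\bar y\in K^M_{m-3}(F)/2$ is the reduction of $y$. The obstruction for $y$ vanishes by hypothesis. Therefore
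$$\beta_8y'\equiv\{2\}\bar y\pmod 2.$$
The norms from $F\otimes L$ form an ideal. This ideal contains the integer $2$ and the symbol $\{2\}=N\{1+\sqrt{-1}\}$. This proves Step 2.

*Step 3: conclusion.*

Since $\pi_1(kgl\wedge P)=0$, the map $\pi_3(kgl\wedge P)\to\pi_3(H\wedge P)$ is onto. By Step 2, we can write $x=B(z)+vx'$ with $x'\in\pi_2(kgl/8)$. Lemma 3.1 gives $\theta_3B(z)\in\mathfrak t$. The operation $\theta_3v$ has weight $2$ and degree $8$, so Proposition 6.1 gives $\theta_3v(x')\in\mathfrak t$. ∎

*End of the proof of Theorem C.* Let $\ell=2$ and $r\in\{2,3\}$. By Lemma 4.1, we may take $\theta=\theta_r$. Its degree divides $8$, so the assertion can be checked after reducing from mod $M$ to mod $8$ coefficients. Since $16\mid M$, Propositions 6.1 and 6.2 apply. Proposition 5.2 then gives all $r\ge4$. ∎

## 7. Chern classes as stable operations

We return to integral coefficients. Let $O(S^{a,b})$ be the class of weakly $S^{a,b}$-cellular pointed motivic spaces of Asok–Bachmann–Hopkins [ABH]. We use two of their results, over $\mathbb Q$.

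**(S1)** The functor $\Sigma^\infty$ sends $O(S^{a,b})$ into $\Sigma^{a,b}SH^{\mathrm{veff}}$, and $\Omega^\infty$ sends $\Sigma^{a,b}SH^{\mathrm{veff}}$ into $O(S^{a,b})$ [ABH, §3.2].

**(S2)** If $q\ge2$ and $X\in O(S^{2q,q})$, then the fibre of $X\to\Omega^\infty\Sigma^\infty X$ lies in $O(S^{4q-1,2q})$.

Statement (S2) is their Freudenthal theorem [ABH, §6]. It is the iterated form of [ABH, Theorem 1], by their estimates for loop spaces and fibre sequences.

Put $X_q=\Omega^\infty\Sigma^{2q,q}kgl$.

**Lemma 7.1.** *Let $q\ge2$, and let $\Lambda$ be $\mathbb Z$ or $\mathbb Z/2$. The map*
$$H^{2r,r}(kgl;\Lambda)\to\widetilde H^{2(q+r),q+r}(X_q;\Lambda)$$
*is bijective for $r<q$ and injective for $r=q$.*

*Proof.* Let $\Sigma D$ be the fibre of the counit $\Sigma^\infty X_q\to\Sigma^{2q,q}kgl$. Very effective spectra have no cohomology in negative weights, and none in weight zero and negative degrees. So it suffices to show that $D$ lies in $\mathcal V=\Sigma^{4q-1,2q}SH^{\mathrm{veff}}$.

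Since $q\ge2$, the spectrum $D$ is very effective. The composite $X_q\to\Omega^\infty\Sigma^\infty X_q\to X_q$ is the identity, so the fibre of the first map is $\Omega^\infty D$. By (S1) and (S2), $\Sigma^\infty\Omega^\infty D\in\mathcal V$.

Let $D'\to D$ be the universal map from an object of $\mathcal V$, and let $G$ be its fibre. Every map from an object of $\mathcal V$ to $G$ is null. The counit $\Sigma^\infty\Omega^\infty D\to D$ lifts to $D'$, so $\Omega^\infty D'\simeq\Omega^\infty D\times\Omega^\infty G$. By (S1), $\Sigma^\infty\Omega^\infty G$ is then a retract of an object of $\mathcal V$. Its counit to $G$ is therefore null, which means that $\Omega^\infty G$ is contractible. Since $\Omega^\infty$ is conservative on very effective spectra, $D'\simeq D$. ∎

Fix $n\ge3$, and put
$$q=\lfloor n/2\rfloor+1,\qquad r=n-q.$$
Then $1\le r<q$. Pull back the Chern class $c_n$ along the natural map $X_q\to BGL\subset\Omega^\infty KGL$. By Lemma 7.1, it comes from a unique class $\theta\in H^{2r,r}(kgl;\mathbb Z)$.

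**Lemma 7.2.** *The class $\theta$ has degree $\pm(n-1)!$. If $r\ge2$, then $\theta$ is divisible by $2$.*

*Proof.* Let $p_i=i!\,ch_i$ be the integral Newton class. Products vanish in the reduced cohomology of a suspension, so Newton's identity gives $p_n=\pm nc_n$ there. On the Bott generator of $S^{2n,n}$ we have $ch_n=\pm1$, and hence $c_n=\pm(n-1)!$. This gives the degree.

Put $a=q-r\in\{1,2\}$, so that $n-a=2r$. Let $\xi$ be the universal class on $BGL$. In the torsion-free group $\widetilde H^{2n,n}(S^{2a,a}\wedge BGL)$, the same identity gives
$$c_n(v^a\times\xi)=\pm\frac{(n-1)!}{(2r)!}\,\Sigma^{2a,a}p_{2r}(\xi).$$
Now pull $c_n$ back along the structure map $S^{2a,a}\wedge X_r\to X_q$. We find that the image of $\theta$ in $\widetilde H^{4r,2r}(X_r)$ is an integer multiple of $p_{2r}$.

Let $r\ge2$. By Lemma 7.1, $\widetilde H^{2r,r}(X_r)=\mathbb Z$, detected on the unit $S^{2r,r}\to X_r$. So $p_r$ is $\pm r!$ times a generator, and in particular it is even. Since $p_{2r}\equiv p_r^2\pmod2$, the class $\theta$ has zero image in $\widetilde H^{4r,2r}(X_r;\mathbb Z/2)$. The injectivity in Lemma 7.1 gives $\theta\equiv0\pmod2$. ∎

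For a local ring $A$ with residue field $\kappa$, and $M$ invertible in $A$, put
$$K_n(A;\mathbb Z/M)^0=\ker\big(K_n(A;\mathbb Z/M)\to K_n(\bar\kappa;\mathbb Z/M)\big).$$
This subgroup contains the image of $K_n(A)$, because $K_n(\bar\kappa)$ is divisible by Suslin's theorem [W, §VI.1].

**Proposition 7.3.** *Let $F$ have characteristic zero, and let $M=\ell^\nu$ with $\nu\ge4$. Then $c_n\colon K_n(F;\mathbb Z/M)\to K_n^M(F)/M$ maps $K_n(F;\mathbb Z/M)^0$ into $(n-1)!\,K_n^M(F)$.*

*Proof.* Let $x\in K_n(F;\mathbb Z/M)^0$, viewed as a map $S^{n,0}\to kgl/M$ over $F$. The obstruction to lifting it from $\Sigma^{2i,i}kgl/M$ to $\Sigma^{2i+2,i+1}kgl/M$ lies in $H^{2i-n}(F,\mathbb Z/M(i))$.

For $2i<n$ this group is zero. For $2i=n$ the lift obtained so far is unique. Its obstruction then vanishes, because $x$ dies over $\bar F$ and $H^0(F,\mu_M^{\otimes i})$ injects into $H^0(\bar F,\mu_M^{\otimes i})$.

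Thus $x$ lifts to some $\tilde x\in\pi_r(kgl/M)_q$, and $c_n(x)=\theta(\tilde x)$. If $r=1$, the last assertion of Theorem C applies. If $r\ge2$, write $\theta=2\theta'$ by Lemma 7.2. Theorem C applied to $\theta'$ gives
$$c_n(x)\in2\Big(\tfrac{(n-1)!}{2}K_*^M(F)+\mathfrak t\Big)=(n-1)!\,K_*^M(F).\qquad∎$$

## 8. Proof of Theorem A

We may assume $n\ge3$. Only the upper bound on the image needs proof.

Let $A$ be local with infinite residue field. By the stability theorem recalled in §1, the pair $(BGL(A),BGL_{n-1}(A))$ has no homology below degree $n$, and its $n$-th homology is $K_n^M(A)$. Hence
$$H^n\big(BGL(A),BGL_{n-1}(A);K_n^M(A)\big)=\operatorname{End}(K_n^M(A)).\tag{8.1}$$
The identity defines a map $BGL(A)^+\to K(K_n^M(A),n)$, which induces $\sigma_n$ on $\pi_n$. On homotopy with coefficients, it induces a compatible natural map
$$\sigma_n\colon K_n(A;\mathbb Z/M)\to K_n^M(A)/M.$$

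**Lemma 8.1.** *For a field $F$ of characteristic zero, $\sigma_n=\pm c_n$ on $K_n(F;\mathbb Z/M)$.*

*Proof.* Evaluate the motivic map $c_n\colon BGL\to K(\mathbb Z(n),2n)$ on $F$. The target is $(n-1)$-connected with $\pi_n=K_n^M(F)$. We obtain a class in $H^n(BGL(F)^+;K_n^M(F))$ that induces $c_n$ on $K_n(F;\mathbb Z/M)$.

This class vanishes on $BGL_{n-1}(F)$. By (8.1), it comes from an endomorphism of $K_n^M(F)$. To compute this endomorphism on $\{a_1,\dots,a_n\}$, pull the class back along the map $(S^1)^n\to BGL_1(F)^n\to BGL_n(F)$ defined by the $a_i$. By the Whitney formula, $c_n$ becomes the product of the first Chern classes of the factors. Its value on the fundamental class is $\pm\{a_1,\dots,a_n\}$, with a sign depending only on $n$. ∎

**Primes invertible in $A$.** Fix a prime $\ell$ and a power $M=\ell^\nu$ with $\nu\ge4$. For a local ring $A$ with infinite residue field and $\ell\in A^\times$, consider the statement
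$$\sigma_n\big(K_n(A;\mathbb Z/M)^0\big)\subset(n-1)!\,\big(K_n^M(A)/M\big).\tag{8.2}$$
We prove it in four steps for all $A$ containing an infinite field. We use Gabber's rigidity theorem [G]: a henselian surjection of $\mathbb Z[1/\ell]$-algebras induces an isomorphism on $K_*(-;\mathbb Z/M)$.

*(a) Fields of characteristic zero.* Combine Proposition 7.3 and Lemma 8.1.

*(b) Infinite fields $F$ of characteristic $p\ne\ell$.* Choose a complete discrete valuation ring $\mathcal O$ with residue field $F$ and fraction field $E$ of characteristic zero. Let $x\in K_n(F;\mathbb Z/M)^0$. By rigidity, it lifts to $\tilde x\in K_n(\mathcal O;\mathbb Z/M)$.

Purely inseparable extensions do not change $K_*(-;\mathbb Z/M)$. So, by rigidity again, $\tilde x$ dies in the strict henselization of $\mathcal O$, and hence over $\bar E$. By (a), the image of $\sigma_n(\tilde x)$ in $K_n^M(E)/M$ is divisible by $(n-1)!$. A specialization map $K_n^M(E)\to K_n^M(F)$ carries this image to $\sigma_n(x)$.

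*(c) Local rings $R$ of smooth schemes over infinite fields.* Let $E$ be the fraction field of $R$. Kerz [Ke, Theorem 1.1] proved that $K_n^M(R)=H^n(R,\mathbb Z(n))$. Gersten injectivity for motivic cohomology then shows that
$$K_n^M(R)/N\to K_n^M(E)/N\quad\text{is injective for every }N\geq1.\tag{8.3}$$
As in (b), an element of $K_n(R;\mathbb Z/M)^0$ dies in the strict henselization of $R$, and hence over $\bar E$. So (8.2) for $R$ follows from (8.2) for $E$.

*(d) Arbitrary local algebras $A$ over an infinite field $k$.* Write $A$ as a quotient of a localization of a polynomial $k$-algebra at a prime ideal, and henselize along the kernel. This gives a henselian surjection $R\to A$, where $R$ is a filtered colimit of rings as in (c) along local maps.

The group $K_n(-;\mathbb Z/M)^0$ commutes with such colimits, since extensions of algebraically closed fields do not change $K_*(-;\mathbb Z/M)$ [W, §VI.1]. So (8.2) holds for $R$. By rigidity, $K_n(R;\mathbb Z/M)^0\cong K_n(A;\mathbb Z/M)^0$. Naturality of $\sigma_n$ gives (8.2) for $A$.

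Let $N_\ell$ be the $\ell$-part of $(n-1)!$. Taking $M$ divisible by $N_\ell$, we conclude that
$$\sigma_n(K_n(A))\subset N_\ell K_n^M(A)\tag{8.4}$$
for every prime $\ell\ne\operatorname{char}k$.

**The prime $p=\operatorname{char}k$.** For a field $F$ of characteristic $p$, Geisser and Levine [GL] proved that $K_n^M(F)\to K_n(F)/p^a$ is surjective for all $a$. Since $\sigma_n$ is multiplication by $\pm(n-1)!$ on symbols, (8.4) holds for $\ell=p$ and infinite fields. By (8.3), it holds for the rings in (c), and hence for their filtered colimits.

Every regular local ring containing $k$ is such a colimit. To see this, apply Popescu's theorem over the algebraic closure $k_0$ of $\mathbb F_p$ in $k$, which is perfect. If $k_0$ is finite, the local rings in the resulting system eventually have residue fields transcendental over $k_0$. Each of them is then essentially smooth over the infinite subfield generated by lifts of a separating transcendence basis.

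Finally, intersect the subgroups in (8.4) over the relevant primes, using the Chinese remainder theorem. This proves both parts of Theorem A. ∎
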